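\documentclass[letterpaper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Symp}{\mathrm{Symp}}
\begin{document}
\title{Quivers, spherical objects, and Artin group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a two-dimensional Calabi--Yau category generated by a configuration of spherical objects, whose shape is an arbitrary finite connected graph without loops. We prove that every spherical object, and up to shift every heart of finite length, is obtained from the standard ones by the action of the Artin group, and that the space of stability conditions is connected. The action is faithful, with no formality assumption. Passing to higher dimensions, we show that the Artin group of any graph injects into the symplectic mapping class group of the corresponding plumbing of $n$-spheres, for all $n\geq2$. For trees and $n\geq3$, we classify the Lagrangian spheres in the plumbing as objects of the Fukaya category.
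\end{abstract}
\maketitle

\section{Introduction}

\subsection{Generalities}

Spherical objects in a triangulated category give rise to a group of autoequivalences, much as simple roots give rise to a reflection group. Khovanov and Seidel \cite{KS} proved that the action of the braid group associated to a chain of such objects is faithful. They also proved that the braid group injects into the symplectic mapping class group of the Milnor fibre of type $(A_m)$.

There are two questions to ask about a general configuration. The first is whether the twists satisfy any relations beyond those of the Artin group. The second is whether they account for everything in the category: can each spherical object be moved to one of the given ones? In terms of Bridgeland's space of stability conditions, the first question is about simple connectivity and the second is close to connectivity \cite{Br3}.

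For Dynkin graphs both are settled. Faithfulness is proved in increasing generality in \cite{ST,BT,QW,NV}, and the two-dimensional classification and connectivity statements in \cite{BDL,HW}. Affine type $A$ is treated in \cite{IU,IUU}. For a general graph, Ikeda \cite{Ik} and Heng and Licata \cite{HL} describe one component of the space of stability conditions. Whether there are others is a real issue, since such spaces can be disconnected \cite{No}. We know of no earlier classification or connectivity theorem which covers general graphs. The purpose of this paper is to prove such theorems.

\subsection{The results}

Let $\Gamma$ be a finite connected graph without loops, with vertex set $I$ and with $a_{ij}$ edges between $i$ and $j$. Its Artin group $A$ has generators $\sigma_i$. Two of them commute if $a_{ij}=0$, satisfy the braid relation if $a_{ij}=1$, and satisfy no relation if $a_{ij}\geq2$. Write $A^+$ for the submonoid which they generate.

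Our triangulated categories are enhanced and linear over an algebraically closed field $k$, and all $\Hom^*(X,Y)$ are finite-dimensional. An object $S$ is \emph{$n$-spherical} if $\Hom^*(S,S)\cong k\oplus k[-n]$ and composition pairs $\Hom^p(S,X)$ perfectly with $\Hom^{n-p}(X,S)$ for all $X$ and $p$. A \emph{$\Gamma$-configuration} is a family $(S_i)_{i\in I}$ of $n$-spherical objects with $\dim\Hom^*(S_i,S_j)=a_{ij}$ for $i\neq j$. We let $\sigma_i$ act by the inverse of the twist along $S_i$. This defines a weak action of $A$ \cite{ST}.

Suppose first that $n=2$, that $\Hom^*(S_i,S_j)$ lies in degree one for $i\neq j$, and that $\D$ is generated by the $S_i$. Then the extension closure $\HH$ of the $S_i$ is the heart of a bounded t-structure. It has finite length and its simple objects are the $S_i$. The basic example comes from the zigzag algebra of $\Gamma$ \cite{HK}, but we allow arbitrary higher products.

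\begin{theorem}\label{th:faithful}
An element $g\in A$ satisfies $g\D^{\leq0}\subset\D^{\leq0}$ if and only if $g\in A^+$. If $g\HH=\HH$ then $g=1$. If $\Gamma$ is not Dynkin and $g\HH=\HH[b]$, then $b=0$.
\end{theorem}

Call $X\in\D$ a \emph{brick} if $\End(X)=k$ and $\Hom^p(X,X)=0$ for $p<0$.

\begin{theorem}\label{th:classify}
{\rm(a)} Every brick lies in $g\HH[b]$ for some $g\in A$ and $b\in\Z$. Every spherical object of $\D$ is isomorphic to some $gS_i$.

{\rm(b)} If $\D$ is $2$-Calabi--Yau, every bounded heart of finite length is of the form $g\HH[b]$.
\end{theorem}

In the Calabi--Yau case with $\Gamma$ not Dynkin, $A\times\Z$ therefore acts simply transitively on the hearts of finite length. Hence each autoequivalence is, in a unique way, the product of an element of $A\times\Z$ and an autoequivalence which permutes the $S_i$.

Let $\Stab(\D)$ be the space of stability conditions having the support property with respect to $K_0(\D)$.

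\begin{theorem}\label{th:stab}
If $\D$ is $2$-Calabi--Yau, $\Stab(\D)$ is connected.
\end{theorem}

Combining this with \cite{HL} and the recent proof of the $K(\pi,1)$ conjecture \cite{O1}, we obtain

\begin{corollary}\label{th:contract}
Suppose that all $a_{ij}\leq2$, and let $\D$ be the $2$-Calabi--Yau category of the zigzag algebra, as in \cite{HL}. Then the whole of $\Stab(\D)$ is contractible.
\end{corollary}

The restriction on $\D$ comes from the covering theorem which we quote. We do not prove contractibility in the generality of Theorem \ref{th:stab}.

Next we let the dimension vary.

\begin{theorem}\label{th:tree}
Let $\Gamma$ be a tree and $n\geq2$. The action of $A$ defined by any $\Gamma$-configuration of $n$-spherical objects is faithful. Every spherical object in the subcategory generated by the $S_i$ is a shift of some $gS_i$.
\end{theorem}

On the symplectic side, let $M$ be any plumbing of copies of $T^*S^n$ according to $\Gamma$. Let $L_i\subset M$ be the core spheres and $\tau_i$ their Dehn twists.

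\begin{theorem}\label{th:plumbing}
{\rm(a)} For every $\Gamma$ and every $n\geq2$, the homomorphism $A\to\pi_0(\Symp(M,\partial M))$, $\sigma_i\mapsto\tau_i$, is injective.

{\rm(b)} If $\Gamma$ is a tree and $n\geq3$, every Lagrangian sphere in $M$ is isomorphic, up to shift in the Fukaya category over $\C$, to the image of some $L_i$ under a product of the $\tau_j^{\pm1}$.
\end{theorem}

For a chain, (a) is the injectivity theorem of \cite{KS} in dimensions $n\geq2$. The range of $n$ is optimal, since injectivity fails for $n=1$ and $\Gamma=E_6$ \cite{Wa}. For (b) in type $A$, compare \cite{AS,Se2}.

\emph{Note.} The closest earlier work is that of OpenAI \cite{O1,O2}. Those papers add a framing vertex to a zigzag algebra and study the orbit of its projective module. They order spherical cosets by the harmonic extensions of layer multiplicities, use convex hulls of classes of subobjects, and exclude isolated layers by a computation of morphisms. Sections \ref{sec:heights} and \ref{sec:orbits} adapt these ideas. Moreover, \cite{O2} determines the stabilizer of the framing object and \cite{O1} determines the centre of $A$. Faithfulness for the zigzag algebra itself can be deduced from this, and we do not claim that case as new.

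The main difference here is that the objects are not known in advance to lie in any particular orbit. There is no framing, and we keep control of both ends of a complex. Induction on the cohomological width follows \cite{HW}, and the treatment of positive braids is related to \cite{BT}. Theorem \ref{th:stab} needs a separate argument, which occupies Section \ref{sec:stab}.

\section{The action on the heart}

Until Section \ref{sec:higher}, $\D$ and $\HH$ are as in Theorem \ref{th:faithful}.

\subsection{The root lattice}

The group $\Lambda=K_0(\D)$ has the basis $\alpha_i=[S_i]$. The Euler form is symmetric, with $(\alpha_i,\alpha_j)=2\delta_{ij}-a_{ij}$. We write $(X,Y)$ for $([X],[Y])$. The generator $\sigma_i$ acts on $\Lambda$ by the reflection $s_i$, and these reflections generate the Coxeter group $W$.

Inequalities between vectors are coordinatewise. A vector $y$ is \emph{antidominant} if $(y,\alpha_i)\leq0$ for all $i$; in that case $wy\geq y$ for all $w\in W$.

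For $T\subset I$ we have the subgroups $A_T$, $W_T$ and the Cartan matrix $C_T$. Call $T$ \emph{spherical} if $W_T$ is finite, or equivalently if $C_T$ is positive definite. We use the following facts from \cite[Theorem 4.3]{Kac}.
\begin{itemize}
\item If $T$ is spherical, $C_T^{-1}$ has nonnegative entries.
\item A connected $T$ is spherical if there is a $v\geq0$ with $0\neq C_Tv\geq0$.
\item If $\Gamma$ is neither Dynkin nor affine, there is a $v\in\Lambda$ with $v_i>0$ and $(v,\alpha_i)<0$ for all $i$.
\end{itemize}

\begin{lemma}\label{lem:cartan}
Let $y\geq0$ and $P=\{i:(y,\alpha_i)>0\}$.

{\rm(a)} If $T$ is spherical and $(y,\alpha_i)=0$ for $i\in T$, then $T\cup P$ is spherical.

{\rm(b)} If $y$ is antidominant with all coordinates positive, then $\{i:(y,\alpha_i)=0\}$ is either spherical or all of $I$.
\end{lemma}

\begin{proof}
Apply the second fact to the restriction of $y$ to a connected component of the set in question. In (a), only the components which meet $P$ need to be considered.
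\end{proof}

\subsection{Twists}

Write $H^p$ for cohomology with respect to $\HH$. For $M,N\in\HH$, the group $\Hom^p(M,N)$ vanishes unless $0\leq p\leq2$. We say that $M$ is \emph{supported on $T$} if its composition factors are among the $S_i$ with $i\in T$. It is \emph{$T$-free} if $\Hom(S_i,M)=0$ for all $i\in T$.

The defining triangles are
\[
\sigma_iX\to X\to\Hom^*(X,S_i)^\vee\otimes S_i,\qquad
\Hom^*(S_i,X)\otimes S_i\to X\to\sigma_i^{-1}X.
\]
In particular $\sigma_iS_i\cong S_i[1]$, and $\sigma_i^{\pm1}X\cong X$ if $\Hom^*(S_i,X)=0$. The long exact sequences, together with duality for $S_i$, give the next statement.

\begin{lemma}\label{lem:twist}
Let $M\in\HH$ and $X\in\D$.

{\rm(a)} $\sigma_iM\in\D^{[-1,0]}$, and it lies in $\HH$ if and only if $\Hom(S_i,M)=0$.

{\rm(b)} $\sigma_i^{-1}M\in\D^{[0,1]}$, and it lies in $\HH$ if and only if $\Hom(M,S_i)=0$. In that case the map $H^0(\sigma_iM)\to M$ is onto.

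{\rm(c)} The kernels and cokernels of the maps $H^p(\sigma_iX)\to H^p(X)\to H^p(\sigma_i^{-1}X)$ are sums of copies of $S_i$. \qed
\end{lemma}

So $A^+$ acts by right t-exact functors, and their inverses are left t-exact. For $w\in W$, let $\sigma_w\in A^+$ be the lift of a reduced expression.

\begin{lemma}\label{lem:atom}
We have $\sigma_w\HH\subset\D^{[-1,0]}$ and $\sigma_w^{-1}\HH\subset\D^{[0,1]}$. Each $M\in\HH$ fits into exact sequences
\[
0\to K\to M\to Q\to0,\qquad 0\to K'\to M\to Q'\to0
\]
with $\sigma_wK\in\HH[1]$, $\sigma_wQ\in\HH$, $\sigma_w^{-1}K'\in\HH$ and $\sigma_w^{-1}Q'\in\HH[-1]$. If $w\in W_T$, then $K$ and $Q'$ are supported on $T$.
\end{lemma}

\begin{proof}
The two inclusions are equivalent, by taking orthogonals. Assume that they hold for $w$. Apply $\sigma_w^{-1}$ to the truncation triangle of $\sigma_wM$. This gives $K\to M\to Q$ with $K\in\D^{[-1,0]}$ and $Q\in\D^{[0,1]}$, and the long exact sequence forces $K,Q\in\HH$. The second sequence is obtained in the same way. The assertion about supports follows from Lemma \ref{lem:twist}(c).

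In particular $\sigma_w^{-1}S_i$ lies in $\HH$ or in $\HH[-1]$, according to the sign of $w^{-1}\alpha_i$. If $s_iw$ is longer than $w$ it lies in $\HH$, so
\[
\Hom(S_i,H^{-1}(\sigma_wM))=\Hom(\sigma_w^{-1}S_i[1],M)=0.
\]
By Lemma \ref{lem:twist}(a), $\sigma_i\sigma_wM\in\D^{[-1,0]}$. This completes the induction on the length of $w$.
\end{proof}

We record two consequences. If $M$ is $T$-free, then $\sigma_wM\in\HH$ for all $w\in W_T$. If $T$ is spherical with longest element $w_T$, then $\sigma_{w_T}S_i\in\HH[1]$ for $i\in T$, so $\sigma_{w_T}M\in\HH[1]$ whenever $M$ is supported on $T$.

Let $\mathcal Q_T(M)$ be the set of quotients of $M$ by subobjects supported on $T$.

\begin{lemma}\label{lem:polytope}
For $w\in W_T$ and $Q\in\mathcal Q_T(M)$ one has $[H^0(\sigma_wM)]\geq w[Q]$. Equality holds for some $Q$.
\end{lemma}

\begin{proof}
The object $H^0(\sigma_wQ)$ is a quotient of $H^0(\sigma_wM)$, and its class is $w[Q]+[H^{-1}(\sigma_wQ)]$. Equality holds for the quotient $Q$ of Lemma \ref{lem:atom}.
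\end{proof}

\section{Harmonic heights}\label{sec:heights}

\subsection{Cells}

Fix $X\in\D$ and $b\in\Z$. Set
\[
U=U_b=\{g\in A: gX\in\D^{\leq b}\},\qquad M_g=H^b(gX).
\]
We make $U$ into a graph by joining $g$ to $\sigma_ig$. For $g\in U$ and $p\in A^+$ we have $pg\in U$ and $M_{pg}=H^0(pM_g)$. On the other hand, $\sigma_i^{-1}g\in U$ if and only if $\Hom(M_g,S_i)=0$. By Lemma \ref{lem:atom},
\begin{equation}\label{eq:back}
\sigma_i^{-1}g\in U\text{ for all }i\in T\quad\Longrightarrow\quad\sigma_w^{-1}g\in U\text{ for all }w\in W_T.
\end{equation}

A \emph{cell} is a coset $c=A_Tg$ with $g\in U$, together with the spherical set $T$, called its \emph{type}. An inclusion of cells means an inclusion of both cosets and types. Any two elements of $c$ have a common multiple under $A_T^+$ \cite{BS}, so $c\cap U$ is connected.

By Lemma \ref{lem:twist}(c), the coordinates of $[M_g]$ outside $T$ are the same for all $g\in c$. Let $y(c)\geq0$ be the rational vector which has these coordinates outside $T$ and satisfies $(y(c),\alpha_i)=0$ for $i\in T$. For $g\in c\cap U$ put
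\[
z(g)=[M_g]-y(c)\in\R^T.
\]
If $c'\subset c$ has type $T'$, then
\begin{align}
y(c)&=y(c')-C_T^{-1}d,& &d_i=(y(c'),\alpha_i)\text{ for }i\in T,\label{eq:up}\\
y(c')&=y(c)+\sum_{j\in T\setminus T'}z_j(g)\,h_j,& &g\in c'\cap U.\label{eq:down}
\end{align}
Here $h_j\geq0$ is the vector which agrees with $\alpha_j$ outside $T'$ and is orthogonal to $\alpha_i$ for $i\in T'$.

Fix positive reals $\omega_i$ which are linearly independent over $\mathbb Q$. The \emph{height} of $c$ is $\sum_i\omega_iy_i(c)$. It determines $y(c)$. Since the denominators of the $y(c)$ are bounded, only finitely many heights lie below any given bound. We call one cell \emph{lower} than another if its height is strictly smaller. A \emph{path} of cells is a sequence in which consecutive terms are related by inclusion.

Given $g\in c\cap U$, define a convex function on $(\R^T)^*$ by
\[
f_g(\theta)=\max\{\theta([Q]-y(c)):Q\in\mathcal Q_T(M_g)\}.
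\]
The vector $y(c)$ is $W_T$-invariant. Lemma \ref{lem:polytope} therefore says that
\begin{equation}\label{eq:f}
f_g(\theta\circ w)=\theta(z(\sigma_wg))\quad\text{if $w\in W_T$ and $\theta(\alpha_i)\geq0$ for all $i\in T$.}
\end{equation}
Thus $f_g$ is linear on each Weyl chamber, and these chambers cover $(\R^T)^*$.

\begin{lemma}\label{lem:link}
Any two subcells of $c$ which are lower than $c$ are joined by a path of such subcells.
\end{lemma}

\begin{proof}
For $g\in c\cap U$, let $N(g)$ be the set of cells $A_{T\setminus\{j\}}\sigma_wg$ with $w\in W_T$ and $z_j(\sigma_wg)<0$. By \eqref{eq:down} these are lower than $c$, and every lower subcell is contained in a member of some $N(g)$.

\emph{Step 1: the members of $N(g)$ can be joined to each other.} By \eqref{eq:f} they correspond to the rays of the Coxeter fan on which $f_g<0$. The cone $\{f_g<0\}$ is convex and is covered by the open stars of these rays. So any two such rays are linked by a chain of such rays, in which consecutive terms lie in a common chamber. The cells belonging to two consecutive terms both contain a cell $A_{T\setminus\{j,j'\}}\sigma_wg$ with $z_j(\sigma_wg)$ and $z_{j'}(\sigma_wg)$ negative. That cell is lower than $c$.

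\emph{Step 2: if $i\in T$, $\sigma_i^{-1}g\in U$ and $N(g)\neq\emptyset$, then $N(g)$ meets $N(\sigma_i^{-1}g)$.} Choose $w$ of minimal length such that $z_j(\sigma_wg)<0$ for some $j$. Suppose that $w=w's_i$ with $w'$ shorter. By Lemma \ref{lem:twist}(b), $M_{\sigma_ig}$ surjects onto $M_g$. By right exactness, $M_{\sigma_wg}$ surjects onto $M_{\sigma_{w'}g}$. Then $z_j(\sigma_{w'}g)<0$, contrary to minimality. So $ws_i$ is longer than $w$, and $\sigma_wg=\sigma_{ws_i}(\sigma_i^{-1}g)$ gives a common member.

\emph{Step 3: for $g,g'\in c\cap U$ there is an $h\in c\cap U$ with $g,g'\in A_T^+h$.} Write $p=ug=u'g'$ with $u,u'$ in the Artin monoid of type $T$. Choose an element $m$ of that monoid having both $u$ and $u'$ as prefixes. Call a prefix $v$ of $m$ good if $v^{-1}p\in U$. Then $u$ and $u'$ are good, and so is any prefix of a good prefix.

If $v\sigma_i$ and $v\sigma_j$ are good, their least common multiple $v\sigma_{w_{\{i,j\}}}$ is a prefix of $m$ \cite{BS}, and it is good by \eqref{eq:back}. By the diamond lemma there is a unique maximal good prefix $v$. Take $h=v^{-1}p$.

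Finally, suppose that $N(g)$ and $N(g')$ are nonempty. Move from $g$ and from $g'$ to $h$ by inverse generators, staying in $U$, and apply Steps 1 and 2.
\end{proof}

\subsection{The obstruction}

A \emph{semibrick} is an object $X$ such that $\Hom^p(X,X)=0$ for $p<0$ and $\End(X)$ is a product of copies of $k$. It is \emph{connected} if there is no decomposition $X\cong X'\oplus X''$ into nonzero summands with $\Hom^*(X',X'')=0$. In this subsection $X$ is a connected semibrick.

Fix a spherical set $T$. A pair $(g,l)$ with $g\in U$ and $l\leq b$ is \emph{admissible} if
\[
\Hom^*(M_g,H^p(gX))=0=\Hom^*(S_i,H^p(gX))\qquad\text{for all }p<l,\ i\in T.
\]

\begin{lemma}\label{lem:clear}
Let $(g,l)$ be admissible, with $l<b$.

{\rm(a)} $\Hom^e(M_g,H^l(gX))=0$ for $e=0,1$.

{\rm(b)} There is a $g'\in A_Tg$ such that $(g',l)$ is admissible and $H^l(g'X)$ is $T$-free. Moreover, $H^p(\sigma_wg'X)\cong H^p(gX)$ for all $p<l$ and $w\in W_T$.
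\end{lemma}

\begin{proof}
Write $Y=gX$, $M=M_g$ and $E=H^l(Y)$. Subscripts denote truncations.

(a) Put $d=l+e-b\leq0$. An element $\xi\in\Hom^e(M,E)$ gives a map
\[
\xi':M[-b]\longrightarrow E[-l][d]\longrightarrow Y_{\geq l}[d].
\]
This lifts to $Y[d]$, because $\Hom^*(M,Y_{<l})=0$. Let $\varphi$ be the composite $Y\to M[-b]\to Y[d]$. If $d<0$ then $\varphi=0$. If $d=0$, the composite $M[-b]\to Y\to M[-b]$ vanishes since $l<b$. Hence $\varphi^2=0$, and again $\varphi=0$.

It follows that $\xi'$ factors through $Y_{<b}[1]\in\D^{\leq b-2}$. Its target lies in $\D^{\geq b-1}$, so $\xi'=0$. Then $\xi[-b]$ factors through $Y_{>l}[d-1]\in\D^{\geq b+1}$, so $\xi=0$.

(b) Suppose that $S_i\subset E$ for some $i\in T$. By (a) we have $\Hom(M,S_i)=0$, so $\sigma_i^{-1}g\in U$. The functor $\sigma_i^{-1}$ fixes $Y_{<l}$ and is left t-exact, so it does not change the cohomology below degree $l$. By Lemma \ref{lem:twist}(c), the pair $(\sigma_i^{-1}g,l)$ is again admissible. Repeat this as long as possible.

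Suppose that we have reached $\sigma_w^{-1}g$. The cohomology in degree $l$ is then $H^0(\sigma_w^{-1}E)$, and
\[
\Hom(S_i,H^0(\sigma_w^{-1}E))=\Hom(\sigma_wS_i,E).
\]
If $ws_i$ is shorter than $w$, then $\sigma_wS_i=\sigma_{ws_i}S_i[1]\in\D^{\leq-1}$ and this group vanishes. So the indices used form a reduced word in $W_T$, and the process stops at some $g'$.

For the last claim, $\sigma_w$ fixes $(g'X)_{<l}$, takes the $T$-free object $H^l(g'X)$ into $\HH$, and takes $\D^{>l}$ into $\D^{\geq l}$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $c$ be a cell of type $T$ such that $y=y(c)$ is nonzero and antidominant. Let $a\leq b$, and suppose that the set $c_a=\{g\in c:gX\in\D^{[a,b]}\}$ is nonempty. Then there is a $g\in c_a$ for which either $z_j(g)<0$ for some $j\in T$, or $gX\in\HH[-b]$.
\end{proposition}

\begin{proof}
We use induction on $|T|$. If $z_j(g)=0$ for some $g\in c_a$ and $j\in T$, the cell $A_{T\setminus\{j\}}g$ has the same vector $y$, and the induction hypothesis applies to it. So we may assume that $z_j(g)>0$ for all $g\in c_a$ and $j\in T$.

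Choose an admissible pair $(g,l)$ with $g\in c_a$ and $l$ maximal. Then $l\geq a$. Suppose that $l<b$. By Lemma \ref{lem:clear}(b) we may assume that $E=H^l(gX)$ is $T$-free and that $\sigma_wg\in c_a$ for all $w\in W_T$.

By \eqref{eq:f}, $f_g(\theta)>0$ for every $\theta\neq0$. Thus $y$ is an interior point, in the affine space $y+\R^T$, of the convex hull of the classes of $\mathcal Q_T(M_g)$. In particular, it is a convex combination of all these classes with strictly positive coefficients.

Let $Q=M_g/K$ belong to $\mathcal Q_T(M_g)$. We have $\Hom(K,E)=0$ because $E$ is $T$-free, and $\Hom^1(M_g,E)=0$ by Lemma \ref{lem:clear}(a). Hence $\Hom^1(Q,E)=0$ and
\[
(Q,E)=\dim\Hom(Q,E)+\dim\Hom^2(Q,E)\geq0.
\]
But $(y,[E])\leq0$, since $y$ is antidominant. Therefore $\Hom^*(Q,E)=0$ for every such $Q$.

Taking $K=0$ gives $\Hom^*(M_g,E)=0$. It follows that $\Hom^*(K,E)=0$ for every subobject $K\subset M_g$ supported on $T$. The convex hull has full dimension, so the largest such $K$ has each $S_i$, $i\in T$, as a composition factor. A composition series now shows that $\Hom^*(S_i,E)=0$ for $i\in T$. So $(g,l+1)$ is admissible, which is a contradiction.

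Hence $l=b$. Then $\Hom^*(M_g,(gX)_{<b})=0$, so $gX\cong M_g[-b]\oplus(gX)_{<b}$. Since $y\neq0$ we have $M_g\neq0$. Connectedness gives $(gX)_{<b}=0$.
\end{proof}

\section{Orbits and stabilizers}\label{sec:orbits}

\subsection{Classification}

\begin{proposition}\label{prop:semibrick}
For every connected semibrick $X$ there are $g\in A$ and $b\in\Z$ with $gX\in\HH[-b]$.
\end{proposition}

\begin{proof}
Choose $a\leq b$, with $b-a$ minimal, such that $gX\in\D^{[a,b]}$ for some $g$. Suppose that $a<b$. Among the cells containing such a $g$, let $c$ have minimal height. Let $T$ be its type.

The vector $y(c)$ is antidominant. Otherwise Lemma \ref{lem:cartan}(a) and \eqref{eq:up} would give a lower cell containing $c$.

If $y(c)\neq0$, apply Proposition \ref{prop:key}. Its first alternative gives a lower cell $A_{T\setminus\{j\}}g$ with $gX\in\D^{[a,b]}$. Its second contradicts the minimality of $b-a$.

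If $y(c)=0$, apply Lemma \ref{lem:clear}(b) to the admissible pair $(g,a)$. The object $M_{g'}$ is supported on $T$, so $\sigma_{w_T}g'X\in\D^{[a,b-1]}$. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:classes}
Let $F$ be a brick. Each $w[F]$, $w\in W$, is either $\geq0$ or $\leq0$.

If $(F,F)>0$, then $F\cong gS_i$ for some $g$ and $i$, so $(F,F)=2$.

If $(F,F)\leq0$, all the $w[F]$ have the same sign. After multiplication by that sign, one of them is antidominant.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:semibrick} we may assume that $F\in\HH$; shifts do no harm, as $S_i[r]=\sigma_i^rS_i$. If $F\not\cong S_i$, one of $\Hom(S_i,F)$ and $\Hom(F,S_i)$ vanishes, because $\End(F)=k$. By Lemma \ref{lem:twist}, one of $\sigma_i^{\pm1}F$ is then a brick in $\HH$, of class $s_i[F]$. Since also $s_i\alpha_i=-\alpha_i$, the first claim follows.

If $(F,F)>0$, there is an $i$ with $(F,S_i)>0$. Unless $F\cong S_i$, the step just described reduces the length of $F$. So we eventually reach a simple object.

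If $(F,F)\leq0$ we never meet a simple object. Every $w[F]$ is then the class of a brick in $\HH$, and one of minimal length is antidominant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:classify}]
Part (a) is contained in the last two statements.

For (b), let $\HH'$ be a bounded heart of finite length. Its simple objects give a basis of $\Lambda$, so there are finitely many, and their sum $X$ is a semibrick. Suppose that $X$ were not connected. By Calabi--Yau duality, $\D$ would split into two nonzero orthogonal subcategories. Each $S_i$ would lie in one of them, which is impossible as $\Gamma$ is connected. Proposition \ref{prop:semibrick} now gives $g\HH'\subset\HH[-b]$, and nested bounded hearts are equal.
\end{proof}

\subsection{Faithfulness}

Now take $X=\bigoplus_iS_i$. This is a connected semibrick, and $U_0=\{g:g\D^{\leq0}\subset\D^{\leq0}\}$.

\begin{lemma}\label{lem:positive}
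$A^+$ is a connected component of $U_0$. If some $p\in A^+$ has $pX\in\D^{\leq-1}$, then $W$ is finite.
\end{lemma}

\begin{proof}
Let $p\in A^+$ and $\sigma_i^{-1}p\in U_0$. We show that $\sigma_i^{-1}p\in A^+$, by induction on the exponent sum of $p$. Since $\sigma_i^{-1}S_i=S_i[-1]$, we have $p\neq1$. So $\sigma_j^{-1}p\in A^+$ for some $j$, and we may assume that $j\neq i$.

By \eqref{eq:back}, $\sigma_w^{-1}p\in U_0$ for all $w\in W_{\{i,j\}}$. The induction hypothesis shows successively that $\sigma_w^{-1}p\in A^+$ for the reduced alternating words $w=s_j,\,s_js_i,\dots$. Their length is bounded by the exponent sum of $p$, so $W_{\{i,j\}}$ is finite. For its longest element $w$ we get $\sigma_i^{-1}p=(\sigma_i^{-1}\sigma_w)(\sigma_w^{-1}p)\in A^+$.

If $pX\in\D^{\leq-1}$, Lemma \ref{lem:atom} shows that all the $\sigma_w^{-1}p$, $w\in W$, lie in $U_0$. They form a connected set containing $p$, so they lie in $A^+$. This bounds the length of $w$.
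\end{proof}

\begin{lemma}\label{lem:descend}
Let $b\geq1$, and let $V$ be the component of $1$ in $U_b$. Then $V\cap U_{b-1}$ is connected.
\end{lemma}

\begin{proof}
We use the cells for $U=U_b$ which meet $V$. A cell $c$ of height zero meets $U_{b-1}$, as one sees by applying $\sigma_{w_T}$, and $c\cap U_{b-1}$ is connected. Any two elements of $V\cap U_{b-1}$ are cells of empty type and height zero, and they are joined by a path of cells. It is therefore enough to replace this path by one of height zero.

Suppose that the maximal height along the path is positive. Let $c_1,\dots,c_r$ be a maximal run of cells of this height, with lower neighbours $c_0$ and $c_{r+1}$. The cells of the run have a common vector $y\neq0$. We will join $c_0$ to $c_{r+1}$ through cells lower than $c_1$. Doing this for every run reduces the maximal height, which can happen only finitely often. Put $P=\{i:(y,\alpha_i)>0\}$, and let $T_s$ be the type of $c_s$.

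\textbf{Case 1:} $P\neq\emptyset$. For $1\leq s\leq r$, let $c_s^+\supset c_s$ be the cell of type $T_s\cup P$, which exists by Lemma \ref{lem:cartan}(a). By \eqref{eq:up} these are lower than $c_1$, and they form a path. If $c_0\subset c_1$, then $c_0\subset c_1^+$. If $c_0\supset c_1$, then by \eqref{eq:up} $T_0$ contains some $i\in P$. The cell of type $T_1\cup\{i\}$ containing $c_1$ is lower than $c_1$, and it lies in both $c_0$ and $c_1^+$. The other end is treated in the same way.

\textbf{Case 2:} $P=\emptyset$. Then $(y,y)\leq0$, so $W$ is infinite. We claim that no $h\in V$ has $hX\in\HH[-b]$. Such an $h$ would satisfy $h\HH=\HH[-b]$. Then $U_b=U_0h$, and $V=A^+h$ by Lemma \ref{lem:positive}. So $h^{-1}\in A^+$ and $h^{-1}X\cong X[b]$, which contradicts the second part of that Lemma.

By Proposition \ref{prop:key}, each of $c_1,\dots,c_r$ therefore has a lower subcell. By \eqref{eq:up}, no cell containing one of them is lower, so $c_0\subset c_1$ and $c_{r+1}\subset c_r$. Two consecutive cells of the run are nested, so they have a lower subcell in common. Lemma \ref{lem:link} now provides the required path.
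\end{proof}

\begin{proof}[Proof of Theorem \ref{th:faithful}]
Let $g\in U_0$. A word for $g$ gives a path from $1$ to $g$ in some $U_b$. By Lemma \ref{lem:descend} and descending induction on $b$, there is such a path in $U_0$. So $g\in A^+$ by Lemma \ref{lem:positive}.

If $g\HH=\HH$, both $g$ and $g^{-1}$ lie in $A^+$, and the exponent sum shows that $g=1$. If $g\HH=\HH[b]$ with $b\neq0$, we may assume that $b>0$, by inverting $g$. Then $g\in A^+$, and $W$ is finite by Lemma \ref{lem:positive}.
\end{proof}

\section{Stability conditions}\label{sec:stab}

In this section $\D$ is $2$-Calabi--Yau. The plan is to find, in each component of $\Stab(\D)$, a point whose set of phases has a gap. Theorem \ref{th:classify} then identifies its heart.

Fix a Euclidean norm on $\Lambda_\R$. The support property for $(Z,\PP)$ says that $\|[F]\|/|Z(F)|$ is bounded on semistable objects. The map $(Z,\PP)\mapsto Z$ is a local homeomorphism, slicings vary continuously, and stability of a given object is an open condition. For these facts see \cite{Br1,Ba}. We also use the following form of the deformation theorem \cite[Theorem 1.2]{Ba}.

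\begin{quote}
Let $q$ be a quadratic form on $\Lambda_\R$ which is nonnegative on the $(Z,\PP)$-semistable classes. Any path $(Z_s)$ starting at $Z$, such that $q$ is negative definite on each $\ker Z_s$, lifts to a path in $\Stab(\D)$ starting at $(Z,\PP)$.
\end{quote}

Stable objects are bricks, so Lemma \ref{lem:classes} applies to them. If $F,F'$ are semistable of phases $\phi,\phi'$, duality gives $\Hom^p(F,F')=0$ unless $\phi\leq\phi'+p\leq\phi+2$.

\subsection{A stable object of full support}

Call $(Z,\PP)$ \emph{generic} if $Z$ takes linearly independent pairs in $\Lambda$ to $\R$-linearly independent pairs. Generic points are dense. The next argument is modelled on the canonical decomposition of a dimension vector of a quiver.

\begin{lemma}\label{lem:exist}
Suppose that $\Gamma$ is neither Dynkin nor affine, and that $(Z,\PP)$ is generic. Then there are a stable object $E$ and a $w\in W$ such that $w[E]$ is antidominant with all coordinates positive.
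\end{lemma}

\begin{proof}
Take $v\in\Lambda$ with $v_i>0$ and $(v,\alpha_i)<0$ for all $i$. Choose stable objects $F_1,\dots,F_r$, with repetitions allowed, such that $\sum[F_s]=v$ and $\sum|Z(F_s)|$ is minimal. The minimum exists by the support property.

\textbf{Claim:} \emph{if two of these objects $F,F'$ have linearly independent classes, then $(F,F')\geq0$.}

After an even shift, and possibly an exchange of the two, their phases satisfy $0<\phi-\phi'<1$. If $(F,F')<0$ there is a nonsplit extension $F'\to G\to F$. The stable factors of $G$ have phases in $[\phi',\phi]$. So each of their central charges is a nonnegative combination of $Z(F)$ and $Z(F')$, and the sum of their absolute values is at most $|Z(F)|+|Z(F')|$.

Equality would mean that all the phases are $\phi$ or $\phi'$. The first Harder--Narasimhan factor $G_1$ of $G$ would then have phase $\phi$ and central charge $Z(F)$. The map $G_1\to F$ would be nonzero, because $\Hom(G_1,F')=0$, and hence an isomorphism. This would split the extension. So the inequality is strict, contrary to minimality. The Claim is proved.

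Let $\rho$ be the sum of those $[F_s]$ with $(F_s,F_s)=2$. No two of them are opposite, by minimality, so $(\rho,\rho)\geq0$ by the Claim.

Suppose that all the remaining classes were $\leq0$. Then $\rho=v+u_1+\dots+u_m$, where by Lemma \ref{lem:classes} each $u_s$ has nonnegative $W$-translates, one of which is antidominant. Hence $(u_s,u_t)\leq0$ and $(v,u_s)\leq0$ for all $s,t$. This gives $(\rho,\rho)\leq(v,v)<0$, a contradiction.

So one of the objects, say $E$, has $(E,E)\leq0$ and $[E]\geq0$. Choose $w$ such that $u=w[E]\geq0$ is antidominant. If $u$ does not have full support, there is a vertex $j$ with $u_j=0$ and $(u,\alpha_j)<0$. Since $wv\geq v$, some $w[F_s]$ has positive $j$-th coordinate. By Lemma \ref{lem:classes} this vector is $\geq0$, so $(u,w[F_s])<0$. It is not proportional to $u$, and this contradicts the Claim.
\end{proof}

\subsection{An unbounded deformation}

\begin{lemma}\label{lem:ray}
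Let $E$ be stable of phase $0$ for $(Z,\PP)$, with $(E,E)\leq0$. Put $\theta=-([E],\cdot)$. Then the ray $Z_s=Z+s\theta$, $s\geq0$, lifts to $\Stab(\D)$.
\end{lemma}

\begin{proof}
Write $Z=\xi+i\eta$. We first find a $t>0$ such that
\begin{equation}\label{eq:ineq}
t\,(E,F)\leq|\eta(F)|\quad\text{for all semistable $F$ with phase in }(-\tfrac18,\tfrac18).
\end{equation}
For phase $0$ this holds with any $t$. Indeed, each stable factor $F'$ of $F$ is either $E$ or has $\Hom^p(E,F')=0$ for $p\neq1$.

Put $\lambda=([E],\cdot)+\kappa\xi$, where $\kappa\geq0$ is chosen so that $\lambda(E)=0$. For small $t>0$ there is a deformation $(Z',\PP')$ with $Z'=Z-it\lambda$, whose slicing is at distance less than $1/8$ from $\PP$, and in which $E$ is still stable of phase $0$. Let $F\in\PP(\phi)$ with $0<\phi<1/8$. Its Harder--Narasimhan filtration for $\PP'$ gives a triangle
\[
F^+\to F\to F^-,\qquad F^+\in\PP'[0,\tfrac14),\quad F^-\in\PP'(-\tfrac18,0).
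\]
Thus $F^+\in\PP(-\frac18,\frac38)$ and $F^-\in\PP(-\frac14,\frac18)$. As an extension of $F$ and $F^+[1]$, the object $F^-$ in fact lies in $\PP(0,\frac18)$.

The phases for $\PP'$ show that $\Hom^p(E,F^-)=0$ for $p\leq0$. The phases for $\PP$, with duality, show the same for $p\geq2$. So $(E,F^-)\leq0$. We also have $\xi(F^+)\geq0$, $\mathrm{Im}\,Z'(F^+)\geq0$ and $\eta(F^-)\geq0$. These four inequalities give in turn
\[
t\,(E,F)\leq t\,(E,F^+)\leq t\lambda(F^+)\leq\eta(F^+)\leq\eta(F).
\]
For $-1/8<\phi<0$, use $Z'=Z+it\lambda$ and the triangle with $F^+\in\PP'(0,\frac18)$ and $F^-\in\PP'(-\frac14,0]$. The same reasoning gives $F^+\in\PP(-\frac18,0)$ and $(E,F^+)\leq0$, and then $t(E,F)\leq t\lambda(F^-)\leq-\eta(F^-)\leq-\eta(F)$. This proves \eqref{eq:ineq}.

If the phase of a semistable $F$ is not within $1/8$ of an integer, the support property bounds $\|[F]\|$ by a multiple of $|\eta(F)|$. Together with \eqref{eq:ineq}, this gives a constant $\gamma$ such that $\xi\theta\geq-\gamma|\xi\eta|$ on all semistable classes. Fix $s_1>0$ and set
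\[
q=\xi^2+s_1\xi\theta+(1+\tfrac12s_1^2\gamma^2)\,\eta^2-\epsilon\|\cdot\|^2.
\]
On semistable classes $q\geq\frac12|Z|^2-\epsilon\|\cdot\|^2$, which is nonnegative for small $\epsilon>0$. On $\ker Z_s$ we have $\eta=0$ and $\xi=-s\theta$, so $q=-s(s_1-s)\theta^2-\epsilon\|\cdot\|^2$. This is negative definite for $0\leq s\leq s_1$. The deformation theorem applies, and $s_1$ was arbitrary.
\end{proof}

\subsection{Connectedness}

\begin{proof}[Proof of Theorem \ref{th:stab}]
The stability conditions with heart $\HH$ form a connected set. Its closure meets the closures of the corresponding sets for the simple tilts $\sigma_i^{\pm1}\HH$; see \cite[Section 5]{Br2}. The component $\Stab^\dagger$ containing it is therefore preserved by $A$, as well as by rotation of phases. So it contains all stability conditions with heart $g\HH[b]$.

Take any component. We are free to move it by an element of $A$. Consider the compact set
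\[
\mathcal N=\{v\in\Lambda_\R:v\geq0,\ \|v\|=1,\ (v,v)\leq0\}.
\]
We claim that the component contains a point at which $\mathrm{Re}\,Z$ has no zero on $\mathcal N$. If $\Gamma$ is Dynkin, $\mathcal N$ is empty. If $\Gamma$ is affine, $\mathcal N$ is a single point, and a small perturbation suffices.

Otherwise, start at a generic point and take $E$ from Lemma \ref{lem:exist}. After applying an element of $A$ and rotating, we may assume that $E$ has phase $0$ and that $[E]$ is antidominant with positive coordinates. Then $\theta=-([E],\cdot)$ is nonnegative on the $\alpha_i$. The set of $i$ with $\theta(\alpha_i)=0$ is not all of $I$, since $\Gamma$ is not affine, so it is spherical by Lemma \ref{lem:cartan}(b). Hence $\theta>0$ on $\mathcal N$. By Lemma \ref{lem:ray} we can replace $Z$ by $Z+s\theta$ with $s$ large, and the claim follows.

At such a point, only finitely many stable classes have phase near $1/2$. Otherwise there would be stable classes $v_m$ with $\|v_m\|\to\infty$ and phases tending to $1/2$. By Lemma \ref{lem:classes}, a subsequence of $\pm v_m/\|v_m\|$ would converge to a point of $\mathcal N$, and $\mathrm{Re}\,Z$ would vanish there.

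So some interval contains no phases, and after rotating we may take it to be $(-\epsilon,\epsilon)$. By the support property, $\mathrm{Im}\,Z$ is then bounded below by a positive constant on the nonzero objects of $\PP(0,1]$. This heart therefore has finite length. By Theorem \ref{th:classify}(b) it is some $g\HH[b]$, so our component is $\Stab^\dagger$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:contract}]
We use \cite[Theorem 1.1]{HL}; for our graphs every stability condition is equivariant in the sense of that paper. It says that $\Stab^\dagger$ covers a space $\Upsilon_{\mathrm{reg}}/W$, with the following description. Let $\Omega_{\mathrm{reg}}/W$ be the usual quotient of the complexified hyperplane complement, which has the homotopy type of the Salvetti complex. Then $\Upsilon_{\mathrm{reg}}/W$ is homotopy equivalent to $\Omega_{\mathrm{reg}}/W$ if $\Gamma$ is Dynkin, and to $S^1\times\Omega_{\mathrm{reg}}/W$ otherwise. Its fundamental group, $A$ or $\Z\times A$, acts on the covering through the twists and the even shifts.

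This action is free by Theorem \ref{th:faithful}, so the covering is universal. The Salvetti complex is aspherical by \cite[Theorem 1.1]{O1}, so $\Stab^\dagger$ is contractible. Finally, $\Stab^\dagger=\Stab(\D)$ by Theorem \ref{th:stab}.
\end{proof}

\section{Higher dimensions and plumbings}\label{sec:higher}

\subsection{Changing the grading}

Order $I$, and orient each edge towards its larger endpoint. The zigzag algebra $B$ has a basis consisting of idempotents $e_i$, loops $\ell_i$, and two opposite arrows $a,a^*$ for each edge. If $a$ goes from $i$ to $j$, then $aa^*=\ell_i$ and $a^*a=-\ell_j$. All other products of arrows and loops vanish.

Give $a$, $a^*$, $\ell_i$ the bidegrees $(1,0)$, $(1,1)$, $(2,1)$, and call the second degree the \emph{weight}. Let $B_n$ be $B$ with bidegree $(p,q)$ placed in degree $p+(n-2)q$. Let $\D_n$ be the homotopy category of twisted complexes over $B_n$, with $S_i=e_iB$. The results of Section \ref{sec:orbits} apply to $\D_2$.

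As in \cite{KS}, the different $n$ are compared through a bigraded category. Let $\mathcal C$ be the homotopy category of bigraded twisted complexes, with differential of bidegree $(1,0)$ and shifts $[p]\langle q\rangle$. Collapsing the bigrading gives objects $c_nX\in\D_n$, with
\[
\Hom^r(c_nX,c_nY)\cong\bigoplus_{p+(n-2)q=r}\Hom_{\mathcal C}(X,Y[p]\langle q\rangle).
\]
The twists are defined on $\mathcal C$ by the same cones, summed over all weights, and $c_n(gX)\cong g\,c_nX$. The trace on $B$ is graded symmetric for the first degree. So $\Hom_{\mathcal C}(X,Y)$ is dual to $\Hom_{\mathcal C}(Y,X[2]\langle1\rangle)$.

Every object has a minimal representative, whose differential has entries in the radical of $B$. It is unique up to isomorphism, and $c_n$ preserves minimality. Consequently, if $c_nX$ is a shift of $S_i$, then so is $X$.

\begin{proposition}\label{prop:graded}
Let $n\geq3$.

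{\rm(a)} If $gS_i\cong S_i$ in $\D_n$ for all $i$, then $g=1$.

{\rm(b)} If $X\in\D_n$ and $\Hom^*(X,X)\cong k\oplus k[-n]$, then $X$ is a shift of some $gS_i$.
\end{proposition}

\begin{proof}
(a) In $\mathcal C$ we have $gS_i\cong S_i[p_i]\langle q_i\rangle$ with $p_i+(n-2)q_i=0$. In $\D_2$ this gives $gS_i\cong S_i[p_i]$. Since $\Gamma$ is connected, all the $p_i$ are equal to one number $p$. Inverting $g$ if necessary, we may assume that $p\geq0$. Then $g\in A^+$ by Theorem \ref{th:faithful}.

The weights of $B$ are nonnegative, so each $\sigma_j$ preserves the subcategory generated by the $S_i\langle q\rangle$ with $q\geq0$. Hence $q_i\geq0$. It follows that $p=0$, and then $g=1$ by Theorem \ref{th:faithful}.

(b) We first lift $X$ to $\mathcal C$, by the equivariance argument for rigid objects used in \cite{Se2}. Represent $X$ by a minimal complex $(P,\delta)$. The group $G$ of degree zero automorphisms of the graded module $P$ acts on the scheme of all differentials on $P$. Since $\Hom^1(X,X)=0$, the orbit of $\delta$ is open.

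The weights of $B$ give an action of $k^\times$ on this scheme, normalizing $G$. The elements of $k^\times$ which preserve the orbit form an open subgroup, hence all of $k^\times$. So the stabilizer of $\delta$ in $G\rtimes k^\times$ surjects onto $k^\times$. It therefore contains a one-parameter subgroup lying over $t\mapsto t^N$ for some $N>0$.

This subgroup defines a grading of $P$ by $\frac1N\Z$, which is compatible with the weights of $B$ and preserved by $\delta$. Since $X$ is indecomposable, only one coset modulo $\Z$ occurs. After translating the grading we obtain $X\cong c_n\widetilde X$ with $\widetilde X\in\mathcal C$.

The bigraded endomorphism space of $\widetilde X$ is two-dimensional. By duality it lies in bidegrees $(0,0)$ and $(2,1)$. Lemma \ref{lem:classes} gives $c_2\widetilde X\cong gS_i$. So $g^{-1}\widetilde X$ is a shift of $S_i$, and we apply $c_n$.
\end{proof}

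\begin{lemma}\label{lem:formal}
Let $n\geq3$, and let $(S_i)$ be a $\Gamma$-configuration with $\Hom^*(S_i,S_j)$ in degree one for $i<j$. Suppose that one of the following holds.
\begin{itemize}
\item $\Gamma$ is a tree.
\item The $A_\infty$-structure on $\bigoplus\Hom^*(S_i,S_j)$ is defined over $\Z/2$ and graded by the fundamental groupoid of $\Gamma$, with one generator for each edge in each direction, and with $\Hom^*(S_i,S_i)$ in the trivial class.
\end{itemize}
Then the category generated by the $S_i$ is equivalent to $\D_n$.
\end{lemma}

\begin{proof}
Take a minimal strictly unital model. Its underlying graded space is that of $B_n$. Consider a nonzero operation $m_r$, $r\geq2$, whose inputs are arrows and loops. If there are $u$ inputs of the form $a^*$ and $u'$ loops, the output has degree $2+u(n-2)+u'(n-1)$. This is at most $n$, so $u'=0$ and $u\leq1$.

If $u=0$, the inputs form an increasing path, and the output would have degree one, which is absurd. If $u=1$, the output is a loop. The inputs then form a closed path which is contractible in $\Gamma$ and has exactly one backward edge. So $r=2$, and the inputs are $a$ and $a^*$.

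Thus the higher products vanish. The products $aa^*$ and $a^*a$ are nonzero by duality. Over $\Z/2$ they are the ones in $B$. For a tree this can be arranged by rescaling the basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tree}]
Since $\Gamma$ is a tree, we can shift the $S_i$ so that $\Hom^*(S_i,S_j)$ lies in degree one for $i<j$. This does not change the twists. For $n=2$ apply Theorems \ref{th:faithful} and \ref{th:classify}(a). For $n\geq3$ apply Lemma \ref{lem:formal} and Proposition \ref{prop:graded}.
\end{proof}

\subsection{Dehn twists}

We use the Fukaya category of closed exact graded Lagrangian submanifolds, as constructed in \cite{Se1}. The main input is \cite[Corollary 17.17]{Se1}: for such a submanifold $L$, the image $\tau_i(L)$ is isomorphic in the derived category to the algebraic twist of $L$ along $L_i$. Here $\tau_i$ carries the grading which is trivial near $\partial M$.

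Inverting all the generators defines an automorphism of $A$. So we may as well consider the homomorphism $g\mapsto[\phi_g]$ which takes $\sigma_i$ to $\tau_i^{-1}$. Then $\phi_g(L_i)\cong gL_i$.

\begin{proof}[Proof of Theorem \ref{th:plumbing}]
(a) Use coefficients in $\Z/2$, extended to the algebraic closure. The manifold $M$ retracts onto $\bigcup L_i$ and has $2c_1(M)=0$. The degrees of the intersection points form a $1$-cochain on $\Gamma$. Regrading the $L_i$ changes it by an arbitrary coboundary. Changing the trivialization of the bicanonical bundle changes its class by an arbitrary element of $H^1(M;\Z)=H^1(\Gamma;\Z)$. We can therefore arrange that $HF^*(L_i,L_j)$ lies in degree one for $i<j$. By Poincar\'e duality, the $L_i$ form a $\Gamma$-configuration in the category which they generate.

The $L_i$ are simply connected, so each generator of a Floer complex between them determines a homotopy class of paths in $\Gamma$. The boundary of a holomorphic polygon is contractible in $M$. Hence the $A_\infty$-structure, and its minimal model, are graded by the fundamental groupoid. For $n\geq3$, Lemma \ref{lem:formal} identifies the generated category with $\D_n$.

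Suppose that $\phi_g$ is isotopic to the identity in $\Symp(M,\partial M)$. Since $n\geq2$, we have $H^1(M,\partial M)=0$. So the isotopy is Hamiltonian, and it lifts to graded automorphisms which are trivial near the boundary. Thus $gL_i\cong\phi_g(L_i)\cong L_i$ for all $i$. Now $g=1$, by Theorem \ref{th:faithful} if $n=2$ and by Proposition \ref{prop:graded}(a) if $n\geq3$.

(b) Take $k=\C$. For a tree and $n\geq3$, the $L_i$ split-generate the Fukaya category of closed exact Lagrangian branes; this is part of \cite[Theorem 1.2]{BJK}. The category which they generate has a bounded t-structure, so it is already closed under direct summands. A Lagrangian sphere $L$ is exact, admits a brane structure, and has $HF^*(L,L)\cong H^*(S^n;\C)$. By Theorem \ref{th:tree}, it is isomorphic to a shift of some $gL_i\cong\phi_g(L_i)$.
\end{proof}

\end{document}
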